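# Critical values and chaotic sections of periodic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every smooth triply periodic surface the directions of chaotic plane sections form a set of measure zero. The surface may have any genus and need not be generic.

## § 1. Introduction

Let $X$ be a closed orientable surface in $\mathbb T^3=\mathbb R^3/\mathbb Z^3$ and let $B\in\mathbb R^3$ be nonzero. The restriction of $B\cdot dx$ to $X$ is a closed 1-form, whose leaves lift to plane sections of a periodic surface. Novikov's paper [N] raised two problems about closed 1-forms. One is to count their critical points; its degenerate case is the subject of [F1, F2]. The other is to describe their leaves, which in our situation are the orbits of electrons in a metal placed in a magnetic field $B$.

Zorich [Z1] and Dynnikov [D1, D2] showed that for pairs $(X,B)$ in general position every unbounded section lies in a straight strip. The remaining sections, called *chaotic*, do occur [D1]. Novikov and Maltsev conjectured that they are rare. In the form recorded in [AHS1], the conjecture says that for every $X$ the chaotic directions have Hausdorff dimension less than two. It has been open whether they even have measure zero, already in genus three; see [P, Question 1] and [DL].

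The answer was known for the polyhedron $\{4,6\,|\,4\}$, whose chaotic set is described by the Rauzy gasket [DD], cf. [Le, AHS2]. Dynnikov, Hubert, Mercat, Paris-Romaskevich and Skripchenko have announced a measure zero theorem for the family of centrally symmetric surfaces of genus three. These results use explicit continued fraction algorithms.

Here we prove that the chaotic directions have measure zero for **every** smooth surface (Theorem 2.4). This follows from a statement about all levels of an arbitrary smooth function (Theorem 2.3).

Our main tool is a convex set $\Omega_\rho$, spanned by the pieces of sections that avoid the critical values by a margin $\rho$. Its polar measures how far $B$ can be moved without destroying these pieces. If the chaotic directions had positive measure, planarity would force $\Omega_\rho$ to have area about $1/\rho$ at most scales. We could then move $B$ to a rational direction and find a closed section there, and this happens too often.

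The balance relation (1) is due to Dynnikov. The estimate of near coincidences of critical values is in the spirit of [KMS, MW], and Proposition 7.3 is an elementary analogue of the spectral gap in [Fo].

## § 2. Main Theorem

**2.1. Trajectories.** Let $F:\mathbb T^3\to\mathbb R$ be smooth, let $c$ be a regular value, and let $\omega$ be the restriction of $B\cdot dx$ to $X_c=F^{-1}(c)$. A *trajectory* is a leaf of $\omega$ lifted to $\mathbb R^3$. It is *chaotic* if it lies in no straight strip of finite width. We call $B\cdot x$ the *height* of $x$.

**Definition.** The pair $(B,c)$ is *nondegenerate* if $c$ is a regular value, the coordinates of $B$ are rationally independent, $\omega$ is a Morse form, and distinct lifted critical points have distinct heights.

**2.2. Minimal components.** We use Maier's theorem [M]. A Morse form, or an interval exchange, splits into finitely many components. In each of them either all regular leaves are closed, or all infinite half-leaves are dense. Components of the second kind are called *minimal*.

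The *rank* of a minimal component $Y$ is the rank of $H_1(Y)\to\mathbb Z^3$. If it is at most two, the trajectories of $Y$ stay near rational planes, and hence lie in strips when $B$ is not rational. So a nondegenerate pair with a chaotic trajectory has a minimal component of rank three.

**2.3. Theorem.** *Let $F$ be any smooth function on $\mathbb T^3$. For almost every $B$, no nondegenerate pair $(B,c)$ has a minimal component of rank three.*

**2.4. Theorem.** *Let $X\subset\mathbb T^3$ be any smooth closed embedded orientable surface. For almost every $B$, no trajectory on $X$ is chaotic.*

*Deduction from Theorem 2.3.* The union of $X$ and a parallel copy is a regular level of a function. By Sard's theorem for the Gauss map, $\omega$ is a Morse form for almost every $B$. Near such a $B$, let $p(B)\ne q(B)$ be lifted critical points. The function $B\cdot(p-q)$ has gradient $p-q\neq0$, so its zero set is null. Thus the level is nondegenerate for almost every $B$. ∎

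## § 3. Examples

**3.1. Example.** Theorem 2.4 applies to the Schwarz P and D surfaces, to the gyroid, and to every nonsingular Fermi surface.

**3.2. Example.** Let $F$ be a Morse function with regular value $0$, such that $F(-x)=-F(x)$ or $F(x+a)=-F(x)$ for some $a$. By [D2], if $B$ has rationally independent coordinates and one level has a chaotic trajectory, then the other levels have only bounded trajectories. By symmetry the chaotic level must be $0$. Hence *for almost every $B$ no level of $F$ has a chaotic trajectory.* This covers the standard model
$$F=\cos2\pi x_1+\cos2\pi x_2+\cos2\pi x_3 .$$

**3.3. Remark.** We do not prove the bound on Hausdorff dimension. For a general function, Theorem 2.3 also leaves aside the directions whose chaotic level is degenerate. Theorem 2.4 has no such exception.

## § 4. Tiles

**4.1.** Fix a nondegenerate pair. No separatrix joins distinct saddles. Closed leaves and separatrix loops have zero period, so they lift to closed curves and persist for nearby pairs. The decomposition of 2.2 therefore persists, although new closed leaves may appear inside a former minimal component.

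Let $Y$ be a minimal component of rank three. After passing to a finite cover of $\mathbb T^3$ and changing coordinates linearly, we assume that $H_1(Y)\to\mathbb Z^3$ is onto. Write $B=(b,1)$ with $b\in\mathbb R^2$, and $\bar x=(x_1,x_2)$.

The boundary of $Y$ consists of loops. The leaves on the two sides of a saddle with a loop come together again, one of them after a detour. We ignore these saddles and continue leaves through them. Let $K$ be the number of the other saddles of $Y$. Then $K>0$, since otherwise $Y$ is a torus with contractible holes and has rank at most two.

From now on a *saddle* is a lift $p=(j,n)$ of one of these $K$ points, where $n\in\mathbb Z^3$. Its height is $y_p=h_j(b,c)+B\cdot n$, and we put $\bar p=\bar n$.

Choose a closed transversal in $Y$. The incoming separatrices cut it into $2K$ intervals, each of which sweeps out a band before its first return. The lifts of these bands are *tiles*, of $2K$ types. A tile has a *floor* saddle $p$ and a *ceiling* saddle $q$, and consists of leaf segments with heights in $(y_p,y_q)$.

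A *path* is a sequence of tiles, each starting on the lifted transversal on which the previous one ends. Its *width* is the height of its lowest ceiling minus that of its highest floor. It is followed by a leaf exactly when its width is positive. This description remains valid for all nearby $(b,c)$.

**4.2. Rotation.** Cut the transversal at the end of one of the intervals, and choose on it a continuous branch $\varphi$ of the angle of the projected leaves. From a point $x$ to its first return $x'$ the tangent rotates by $\varphi(x')-\varphi(x)+2\pi w(x)$, where $w$ is an integer step function.

The ignored saddles cause no jumps of $w$. Indeed, their other separatrices start outside the plane disc bounded by the loop, so the detour is isotopic to the direct route.

At the $j$-th saddle write $\nabla F=\lambda_jB$. Raising the plane through this saddle changes the total rotation of the two nearby branches by $2\pi\sigma_j$, where $\sigma_j=\operatorname{sign}\lambda_j$ for a suitable orientation. Thus $w$ jumps only at heights in the sets $h_j+B\cdot\mathbb Z^3$, and the jumps belonging to $j$ add up to $\sigma_j$. Consequently $\int w=B\cdot n_0-\sum\sigma_jh_j$ for a constant $n_0\in\mathbb Z^3$.

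An embedded arc crossing a round disc has total rotation bounded by an absolute constant. If no leaf through the tiles is closed in $\mathbb R^3$, Birkhoff's theorem therefore gives $\int w=0$, that is,
$$\sum\sigma_jh_j(b,c)=B\cdot n_0.\tag1$$
Since $\partial h_j/\partial c=1/\lambda_j$, this determines a smooth function $c(b)$. From now on $h_j(b)=h_j(b,c(b))$.

**4.3. Drift.** Cap the loops of the original $Y$ by plane discs. The trajectories in the interior of $Y$ are unbounded, so they miss these discs. Hence any closed curve in $Y$ can be pushed off the resulting 2-cycle. As $Y$ has rank three, this cycle is homologous to zero. The same then holds for nearby pairs, and so
$$\int_Y dx_i\wedge\omega=0,\qquad i=1,2,3.\tag2$$

Fix a small closed disc around the original $b$. Let $S$ be the compact set of its points at which no closed path has positive width. Let $S^*\subset S$ consist of the points at which distinct saddles have distinct heights. For $b\in S^*$ there are no saddle connections, since a loop would produce closed leaves. So $Y$ is minimal.

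**4.4. Proposition.** *The set $S^*$ has measure zero.*

This implies Theorem 2.3. Sort the nondegenerate pairs by the number of maximal families of closed leaves. A nearby pair with the same number has no new closed leaves. If it has a component of rank three, it therefore satisfies $c=c(b)$ and $b\in S^*$ for one of the finitely many $Y$. For each value of the number, countably many neighbourhoods suffice.

The rest of the paper proves Proposition 4.4. The letter $C$ denotes constants depending only on the data of this section, and $\rho$ is small compared with the widths of the tiles.

## § 5. Spans and links

**5.1. Notation.** A *class* $u=q-p$ is a difference of two saddles, regarded as an element of $\mathbb Z^K\oplus\mathbb Z^3$. Put $y(u)=y_q-y_p$ and $\bar u=\bar q-\bar p$.

Let $\Delta\subset\mathbb R^2$ be a large disc centred at $0$. The *span* of a path is the convex hull of $\Delta$ and all vectors $\bar q-\bar p$, where $p,q$ are saddles of its tiles. A symmetric convex set $\Omega\supset\Delta$ has a norm $\|\cdot\|_\Omega$ and a polar $\Omega^\circ$. Choose $\Delta$ so large that adding a tile at each end of a path at most doubles its span, and so that the derivative with respect to $b$ satisfies
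$$|\partial_\mu y(u)-\mu\cdot\bar u|\le\tfrac12\qquad\text{for }\mu\in\Delta^\circ.\tag3$$
The left side vanishes when $u\in\mathbb Z^3$.

Let $\Omega_\rho(b)$ be the convex hull of the spans of all paths of width at least $2\rho$. Induction on the length of a path, using (3), gives
$$\Omega_{2\rho}(b')\subset\Omega_\rho(b)\qquad\text{if }b'-b\in\tfrac\rho2\,\Omega_\rho(b)^\circ.\tag4$$

A leaf makes a *$\rho$-passage at $p$* when it crosses a tile with floor or ceiling $p$ at a height within $\rho$ of $y_p$. The difference of heights is the *value* of the passage. Up to translation, the passages form $4K$ intervals of length $\rho$, called *gates*. A leaf segment without $\rho$-passages is *$\rho$-free*.

A *strand* is a leaf segment from a passage at $p$ to a later passage at $q$. Its class is $q-p$. We record a strand by $p$, $q$ and the tiles strictly between the two passages, and freeness refers to these tiles. A *$\rho$-link* is a strand between consecutive $\rho$-passages.

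Up to translation, there are at most $CA^2$ strands that join $\rho$-passages and contain at most $A$ of them. Indeed, the itinerary up to the $k$-th return changes only at starting points whose leaf meets a saddle or the end of a gate by that time. There are at most $Ck$ such points.

For $b\in S^*$ the set $\Omega_\rho$ is bounded, by minimality. The links form a connected graph with $K$ vertices and at most $C$ edges. The classes of its cycles generate $\mathbb Z^3$, because the first return loops to a transversal segment generate the homology of a minimal surface foliation [Z2].

Since the gates have total length $4K\rho$, some link crosses at least $1/(C\rho)$ tiles. These tiles are distinct and meet one plane. Hence
$$\operatorname{area}\Omega_\rho\ge1/(C\rho).\tag5$$

Put $\varepsilon_t=2^{-t}\varepsilon_0$, with $\varepsilon_0$ small, and write $\Omega_t$ and $\|\cdot\|_t$ for the objects at scale $\varepsilon_t$. The *length* $|u|_t$ is the least number of classes of $\varepsilon_t$-links, with signs, whose sum is $u$. Let $M_t$ be the least number such that every $\varepsilon_t$-link has at most $M_t\rho/\varepsilon_t$ $\rho$-passages whenever $\varepsilon_t\le\rho\le4\varepsilon_0$. For $s\le t$ we have
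$$|u|_s\le M_t2^{t-s}|u|_t,\qquad \Omega_t\subset CM_t2^{t-s}\Omega_s.\tag6$$

A *spiral* is a bi-infinite path that is periodic up to translation. If $v$ is the translation along a minimal period, put $\delta=|B\cdot v|$. Let $H$ be the largest width of a period. A stretch of $k$ periods has width $H-k\delta$, up to an error $2\delta$.

**5.2. Lemma.** *Let $b\in S^*$.*

(a) *If a $\rho$-free segment contains tiles $\tau$ and $\tau+n$, with $n\ne0$ and $|B\cdot n|\le\rho/2$, then it lies in a spiral with $\delta\le|B\cdot n|$ and $H\ge2\rho$. Within one period, tiles of the same type differ in height by at least $\rho/2$.*

(b) *Consider a path of positive width made of $k$ periods of a spiral with $\delta\le\rho$. If $k\delta\ge9\rho$ or $H\ge13\rho$, its span lies in $C\Omega_\rho$.*

(c) *Up to translation, at most $2K$ spirals satisfy $10\delta\le\rho\le H/10$.*

*Proof.* (a) The leaf through $\tau+n$ is a translate of a leaf through $\tau$ whose height is changed by less than $\rho$. That leaf follows the original tiles, which proves periodicity. Two periods are followed by a $\rho/2$-free leaf. Two tiles violating the last claim would, by the same argument, give these two periods a shorter period. This contradicts minimality.

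(b) If $k\delta\ge9\rho$, each third of the path has width at least $2\rho$. Otherwise the whole path does.

(c) Take the leaf lying $2\rho$ above the highest floor of a period. It is $\rho$-free for two periods. If two spirals give the same type of tile, they give the same leaf, and by (a) they coincide. ∎

**5.3. Lemma.** *Let $A\ge1$ and $\eta>0$. Let $E$ be the set of $b\in S$ for which there exist:*

- *at most $C$ strands, each $\rho/2$-free, joining $2\rho$-passages and containing at most $A$ $4\rho$-passages;*
- *a nonzero class $u$, which is an integer combination of their classes with coefficients of modulus at most $A$, such that $|y(u)|\le\eta\rho\|\bar u\|_\Omega$ and either $\|\bar u\|_\Omega\ge1$ or $u\in\mathbb Z^3$.*

*Here $\Omega$ is the convex hull of the spans of the strands. Then $\operatorname{area}E\le C\eta A^C$.*

*Proof.* Fix the strands, up to translation, and fix $u$. Let $E'$ be the corresponding part of $E$. Choose $\mu\in\Omega^\circ$ with $\mu\cdot\bar u=\|\bar u\|_\Omega$. By (3), $\partial_\mu y(u)\ge\|\bar u\|_\Omega/2$. So $E'$ meets each line $b+\mathbb R\mu$ within a parameter interval of length $4\eta\rho$. Hence
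$$\operatorname{area}E'\le C\eta\operatorname{area}E'',\qquad E''=E'+[0,\rho/10]\,\mu .$$
At each point of $E''$ the strands still exist, join $3\rho$-passages, and contain at most $A$ of them. By the count in 5.1, a point belongs to at most $CA^C$ of the sets $E''$. Summing proves the lemma. ∎

**5.4. Corollary.** *For $R\ge1$, the set of $b\in S^*$ with $\Omega_{t+1}\not\subset R\,\Omega_t$ has area at most $C/R$.*

*Proof.* Put $\rho=\varepsilon_t$ and assume that $R$ is large. Some $\rho/2$-free segment has span not contained in $R\Omega_t$. It has at least $R/C$ $\rho$-passages, so two of them lie within $C\rho/R$ of each other in one gate.

By 5.2(a) the segment consists of $k$ periods of a spiral, each with at most $C$ $4\rho$-passages. Therefore $k\|\bar v\|_t\ge R/2$. By 5.2(b), $k\delta<9\rho$, and so $|B\cdot v|\le18\rho\|\bar v\|_t/R$. Apply Lemma 5.3 to one period starting at a $\rho$-passage. Its span lies in $C\Omega_t$. ∎

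## § 6. Planarity and growth

**6.1. A typical scale.** Suppose that $S^*$ has positive measure. Give $S^*\times\{1,\dots,N\}$ the normalized product measure, and form the ultraproduct over $N$ with its Loeb probability measure [Lo]. We write its points as $(b,t)$ and put $\varepsilon=\varepsilon_t$. The shift $t\mapsto t+1$ preserves the measure, so the theorems of Poincaré and Birkhoff apply.

All our quantities now take hyperreal values. We write $x\lesssim y$ if $x/y$ is bounded by an ordinary real number, which may depend on $(b,t)$. We write $x\ll y$ if $x/y$ is infinitesimal. In expressions such as $t+k$, the number $k$ is an ordinary integer. A strand is *short* if it has boundedly many $R\varepsilon$-passages for each ordinary $R$.

Call a spiral *tall* if $\delta\ll\varepsilon\ll H$. Almost surely every spiral with $\delta\ll\varepsilon\lesssim H$ is tall. Indeed, by 5.2(c), for large $d$ at most $CN/d+C$ spirals have $H/\delta\ge2^d$ and $H\ge\varepsilon_{2N}$. Each of them has $H$ within a factor $R$ of $\varepsilon_t$ for only $O(\log R)$ values of $t$.

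By 5.2(a), an $\varepsilon_{t+k}$-free segment therefore either lies in a tall spiral, or its tiles of equal type differ in height by $\gtrsim\varepsilon$. In the second case it is short. If there is no tall spiral, all $M_{t+k}$ are finite.

By Corollary 5.4 the increments of $\log\operatorname{area}\Omega_t$ are uniformly integrable. Taking standard parts, Birkhoff's theorem gives a growth rate
$$\chi=\lim_{k\to\infty}\frac1k\log_2\frac{\operatorname{area}\Omega_{t+k}}{\operatorname{area}\Omega_t},\qquad\text{and}\qquad \mathbb E\chi\ge1\tag7$$
by (5).

For $n,n'\in\mathbb Z^3$ put $z(n,n')=(B\cdot n)\bar n'-(B\cdot n')\bar n$. Then
$$\det(m,n,n')=(B\cdot m)\,\bar n\wedge\bar n'-\bar m\wedge z(n,n').\tag8$$

We also need *loop erasure*. On a leaf segment, jump from the first $\rho$-passage to the last passage through the same gate, follow the next link, and repeat. This writes each vector $\bar q-\bar p$ of the segment as an element of $C\Omega_\rho$ plus at most $4K$ vectors $\pm\bar n$. Each $n$ is the class of a substrand from a gate to itself.

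**6.2. Lemma.** *If $\chi>0$, there are short strands with classes $n_1,n_2\in\mathbb Z^3$, starting at the same saddle, such that $|B\cdot n_i|\gtrsim\varepsilon$ and $\|z(n_1,n_2)\|_t\gtrsim\varepsilon$.*

*Proof.* Given $k$, there are $k'>k$ and an $\varepsilon_{t+k'}$-free segment whose span is not contained in a prescribed large multiple of $\Omega_{t+k}$. By 5.2(b) this segment is not in a tall spiral. Loop erasure gives a short strand of class $n$ with
$$\|\bar n\|_{t+k}\ge1,\qquad\|\bar n\|_{t+k'}\le1,\qquad\varepsilon\lesssim|B\cdot n|\le\varepsilon_{t+k}.$$
Repeat this with a new $k$, larger than $k'$ and such that $2\varepsilon_{t+k}\le|B\cdot n|$, and continue. Two of the strands obtained start at the same saddle, up to translation. For the later value of $k$ they satisfy $\|z(n_1,n_2)\|_{t+k}\ge|B\cdot n_1|/2$. ∎

An *arc* is a strand joined to its two saddles by small segments in the end tiles. We project curves to the plane by $x\mapsto\bar x$.

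**6.3. Lemma.** *Suppose that two arcs, or an arc and a leaf, have all their heights in an interval of length $\rho$, and that their projections meet. From the meeting point they run through the same tiles, possibly none, until both make a $C\rho$-passage at one saddle.*

*Proof.* The two points with equal projections are at distance at most $\rho$. Since the surface is compact and embedded, they are joined in it by a curve of length $C\rho$. So either both curves cross tiles adjoining a saddle whose height is within $C\rho$ of theirs, or they cross a common tile. In the second case follow them forward. Either a saddle at an intermediate height separates them, or one of them ends with a passage in a common tile. ∎

**6.4. Lemma.** *If there is no tall spiral, then $|\bar n\wedge\bar n'|\lesssim1/\varepsilon$ for all $n,n'\in\mathbb Z^3$ of bounded length.*

*Proof.* Assume that $\bar n\wedge\bar n'\ne0$. Represent $n,n'$ by chains of boundedly many links starting at one saddle. Their commutator is a closed chain of short arcs, with heights in an interval of length $\lesssim\varepsilon$. Let $\Gamma$ be its projection, and let $U$ be the union of $\Gamma$ and the bounded components of its complement.

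The winding numbers of the translates of $\Gamma$ by $\mathbb Z\bar n+\mathbb Z\bar n'$ add up to $\pm1$. So the corresponding translates of $U$ cover the plane, and $\operatorname{area}U\ge|\bar n\wedge\bar n'|$.

Now translate $U$ by the vectors $\bar g$ with $g\in\mathbb Z^3$ and $|B\cdot g|\le\varepsilon$. These vectors have density $2\varepsilon$. Distinct translates of $U$ cannot be nested, so they meet only if the translates of $\Gamma$ meet. By Lemma 6.3 and shortness, each translate meets boundedly many others. Hence $\varepsilon\operatorname{area}U\lesssim1$. ∎

**6.5. Lemma.** *If there is a tall spiral, then $\chi=0$.*

*Proof.* Suppose that $\chi>0$, and take $n_1,n_2$ from Lemma 6.2, starting at a saddle $q$. We shall draw the graph $K_{3,3}$ in the plane.

Some $\varepsilon$-link lies in a tall spiral. Since the graph of links is connected, a chain of short links joins $q$ to an end $p$ of such a link. Let $v$ be the translation of its spiral. Then $p$ is a floor or a ceiling of the spiral, say a floor, and its height is within $o(\varepsilon)$ of the highest floor of the adjacent period. We have $|B\cdot v|\ll\varepsilon$ and $\|\bar v\|_t\ll1$. With Lemma 6.2, this shows that $n_1,n_2,v$ satisfy no relation with ordinary integer coefficients.

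Change signs so that $B\cdot n_1>0>B\cdot n_2$. Define $g_0=0,g_1,\dots$ by adding $n_1$ when the current height is negative, and $n_2$ otherwise. Translates of the two strands form a chain $\alpha$ through the points $q+g_k$. Its heights stay within $R_0\varepsilon$ of $y_q$, for an ordinary $R_0$.

Choose an ordinary $R$ much larger than $R_0$. Choose a bounded multiple $g_*$ of $n_1$ such that $p+g_*$ lies at least $R\varepsilon$ below $q$. Let $\beta$ be the leaf of height $y_q$ in the spiral translated by $g_*$. Each of its periods is short, by 5.2(a). Join $q$ to $p+g_*$, and then to $\beta$, by a bounded chain $e$ of short arcs and a small segment.

For a large ordinary $Q$ and $i,j\in\{1,2,3\}$, consider the projections of
$$\alpha_j=\alpha+jQv,\qquad\beta_i=\beta+g_{iQ},\qquad e_{ij}=e+g_{iQ}+jQv .$$
Here $\alpha$ and $\beta$ are cut off after $4Q$ steps and $4Q$ periods respectively. The last segment of $e_{ij}$ is adjusted to end on $\beta_i$.

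These curves consist of translates of finitely many short pieces, and their heights lie in a range independent of $Q$. By Lemma 6.3, two pieces can meet only if the difference of their translation vectors belongs to a fixed finite set. So for large $Q$ the $\alpha_j$ are pairwise disjoint, the $\beta_i$ are pairwise disjoint, and $e_{ij}$ meets none of the other curves except $\alpha_j$ and $\beta_i$.

Finally, $\alpha_j$ misses $\beta_i$. Otherwise a piece of $\alpha_j$ would follow the leaf $\beta_i$ until that leaf makes a $CR_0\varepsilon$-passage. This takes unboundedly many periods, which contradicts shortness. We have embedded $K_{3,3}$ in the plane, which is impossible. ∎

Suppose now that there is no tall spiral. By (8) and Lemma 6.4, the largest determinant $D_t$ of three simple cycles of links is finite. Put
$$\theta_t=\max\|z(n,n')\|_t/\varepsilon_t ,$$
where $n,n'$ range over the simple cycles. Call $(b,t)$ *tight* if $\operatorname{area}\Omega_t\lesssim1/\varepsilon$, and *loose* otherwise.

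At a loose point, choose coordinates in which $\Omega_t$ lies between the discs of radii $1$ and $2$. By Lemma 6.4 the standard parts of all $\bar n$, for $n$ of bounded length, lie on one line $\ell$. By loop erasure, $\Omega_{t+k}$ lies within distance $C$ of $\ell$. So its area is comparable to its diameter $L_k$, and it contains a segment of $\ell$ of length $L_k/C$.

**6.6. Proposition.** *Almost surely there is no tall spiral, $\chi=1$, and $\theta_t\gtrsim1$. At almost every loose point $L_k=2^{k-o(k)}$, and*
$$\max\|z(n,n')\|_t\ge\theta_{t+k}L_k2^{-k}\varepsilon/C,\tag9$$
*where $n,n'$ range over the simple cycles at scale $t+k$.*

*Proof.* At a tight point, recurrence of $\varepsilon_t\operatorname{area}\Omega_t$ gives $\chi=1$. At a loose point $L_k\le CM_{t+k}2^k$ by (6), and recurrence of $M_t$ gives $\chi\le1$. If there is a tall spiral, then $\chi=0$. Now (7) forces $\chi=1$ almost surely.

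Lemma 6.2 and bilinearity of $z$ give $\theta_t\gtrsim1$. The last two claims follow from the description of $\Omega_{t+k}$ above. ∎

## § 7. Colliding critical values

**7.1. Lemma.** *Given $\kappa>0$, there are ordinary numbers $M,T,A$ with $M\le2^T$ such that the following holds with probability greater than $1-\kappa^2$. We have $M_t,M_{t+T}\le M$, and*
$$|u|_t\le2^{\kappa T}|u|_{t+T}+A\qquad\text{whenever }\bar u\in2\Omega_t,\ |y(u)|\le\varepsilon_t.\tag{10}$$

*Proof.* Fix $T$. Below, $O(1)$ denotes a finite bound independent of $u$. Subtracting at most $K$ links of scale $t+T$, replace $u$ by a vector $m\in\mathbb Z^3$ with $\|\bar m\|_t\lesssim1$ and $|B\cdot m|\lesssim\varepsilon$. Cramer's rule for a triple of simple cycles with the largest determinant gives
$$|m|_t\le C\max|\det(m,n,n')|+CD_t ,$$
where $n,n'$ range over the simple cycles at scale $t$. At a tight point the right side is $O(1)$.

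At a loose point, let $z=z(n,n')$, and let $z'$ attain the maximum in (9) for $k=T$. By (8) and Lemma 6.4,
$$|\det(m,n,n')|\le|\bar m\wedge z|+O(1),\quad|\bar m\wedge z'|\le D_{t+T}|m|_{t+T}+O(1),\quad|z\wedge z'|\lesssim\varepsilon .$$
Apply $\|\cdot\|_t$ to the identity $(\bar m\wedge z)z'=(\bar m\wedge z')z-(z\wedge z')\bar m$. Since $\|z\|_t\le C\varepsilon$, we obtain
$$|m|_t\le\frac{CD_{t+T}2^T}{\theta_{t+T}L_T}\,|m|_{t+T}+O(1).$$
The distributions of $D_{t+T}$ and $\theta_{t+T}$ do not depend on $T$, and $L_T=2^{T-o(T)}$. So the probability that the coefficient exceeds $2^{\kappa T}$ tends to zero as $T\to\infty$. Choose $M$, then $T$, then $A$ sufficiently large. ∎

**7.2. Proposition.** *Almost surely, every nonzero class of bounded length has $|y(u)|\gtrsim\varepsilon$.*

*Proof.* Fix a small $\kappa$, and call a point *good* if it has the properties in Lemma 7.1. Put $t_i=t-iT$. In this proof the index $i\ge1$ runs over all values with $t_i\ge0$. By the one-sided maximal inequality, outside a set of probability $\kappa$, at most $\kappa k$ of the points $(b,t_1),\dots,(b,t_k)$ are bad, for every $k$. We work outside this set.

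Suppose that $u\ne0$, $|u|_t\le l$ and $|y(u)|\le\eta\varepsilon$, where $l$ and $\eta<1$ are ordinary. We claim that $\bar u\notin2\Omega_{t_k}$ for some good $t_k$. Otherwise (6), applied at the earliest good time, gives $|\bar u|\lesssim2^{\kappa t}$. But (3), the Borel–Cantelli lemma and the definition of $S^*$ give $|y(u)|\gtrsim(1+|\bar u|)^{-3}$ almost surely, uniformly in $u\ne0$. For $\kappa<1/3$ this is a contradiction.

Take the least such $k$. Use (10) at the good indices before $k$. Use (6) on each run of bad indices and at the last step, which costs a factor of at most $2^{2T}$ per step. This gives
$$|u|_{t_k}\le(l+kA)\,2^{2T+3\kappa kT}.$$
Apply Lemma 5.3 to the links at scale $t_k$, whose spans lie in $2\Omega_{t_k}$. The probability that such a $u$ exists is at most
$$\frac C{\operatorname{area}S^*}\sum_{k\ge1}\eta\,2^{-kT}\Big(4M+(l+kA)2^{2T+3\kappa kT}\Big)^C .$$
The series converges if $\kappa$ is small in terms of $C$. Let $\eta\to0$, then $l\to\infty$, then $\kappa\to0$. ∎

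**7.3. Proposition.** *Almost every point is tight.*

*Proof.* Rescale the $\varepsilon$-gates to unit length and take the standard part of their first return map. This is an ordinary interval exchange. We first show that it is minimal.

By Proposition 7.2, a leaf cannot return to a gate, after boundedly many passages, with an infinitesimal change of rescaled value. This excludes periodic components. Nor can a leaf make two passages of infinitesimal rescaled value within boundedly many steps. Two consecutive such passages would occur at the same saddle, which would then have a separatrix loop.

Suppose that an interior point of a gate separates two components. In one of the two directions, its leaf makes no infinitesimal passage in boundedly many steps. In that direction all its returns are boundary points of components or outer ends of gates. There are finitely many of these, so a value repeats, which is impossible. Thus each component is a union of gates.

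Two gates adjoining one separatrix follow it to an interior point of a gate, so they lie in the same component. Hence so do all four gates of a saddle. The links at scale $t+1$, with their heights slightly shifted, join interior points of gates and connect all the saddles. This proves minimality.

Call the set of starting points of a given link a *band*. By minimality, some finite orbit avoiding the discontinuities crosses the interiors of all bands of positive limiting length. Nearby orbits do the same, and they avoid the gates of scale $t+T$ if $T$ is large. So almost every point has the following property, for some ordinary $T$ and $\eta>0$:

(∗) *The $\varepsilon_{t+T}$-links that cross every such band have starting points of total length at least $\eta\varepsilon_t$.*

By Birkhoff's theorem, (∗) holds at $(b,t+k)$, with the same $T$ and $\eta$, for a set of $k$ of positive density.

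Now let the point be loose, and let $\mu$ be the coordinate along $\ell$. Let $f_k$ be the function on the gates of scale $t+k$ whose value is $\mu(\bar u)$, where $u$ is the class of the outgoing link. It has integral zero, by (2). Let $I_k$ be the standard part of $\varepsilon^{-1}\int|f_k|$.

Later links are concatenations of earlier ones, so $I_k$ does not increase. Both $f_k$ and $-f_k$ reach at least $2^kI_k/(8K)$, up to infinitesimals, on bands of positive limiting length. When (∗) holds at $t+k$, these values cancel along the links in (∗), so that
$$I_{k+T}\le\Big(1-\frac\eta{4K}\Big)I_k .$$
Thus $I_k$ decays exponentially.

A link of scale $t+k+1$ persists as a strand over an interval of heights of length $\varepsilon_{t+k}/4$. At each of these heights it consists of at most $4M_{t+k+1}$ links of scale $t+k$. Integrating over the heights gives $|\mu(\bar u)|\le CM_{t+k+1}2^kI_k$, up to infinitesimals. By (9),
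$$\theta_{t+k+1}L_{k+1}2^{-k}\le CM_{t+k+1}I_k .$$
Let $k\to\infty$ along a sequence on which $M_{t+k+1}$ and $1/\theta_{t+k+1}$ stay bounded. This contradicts $L_k=2^{k-o(k)}$. ∎

## § 8. Closed trajectories

**8.1. Lemma.** *Almost surely there are a parameter $b'\in b+\varepsilon\Omega_t^\circ$ and a closed path $\gamma$, such that $\gamma$ has width $\gtrsim\varepsilon$ at $b'$ and its span lies in a bounded multiple of $\Omega_t$.*

*Proof.* Give $\mathbb R^3$ the norm $\max(\|\bar x\|_t,|B\cdot x|/\varepsilon)$. Its unit ball has bounded volume by Proposition 7.3, and the simple cycles provide three independent lattice vectors of bounded norm. By Minkowski's second theorem, $\mathbb Z^3$ has a basis in which this norm is comparable to the Euclidean one. We take standard parts in this basis.

Choose saddles $p_j=(j,n_j)$, joined to $p_1$ by at most $K$ links. Define $\xi_j\in\mathbb R^3$ by
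$$B\cdot\xi_j=y(p_j-p_1),\qquad\bar\xi_j=\nabla_b\,y(p_j-p_1).$$
These vectors are bounded, by (3). Bounded lattice vectors have bounded length, as in Lemma 7.1. So by Proposition 7.2 the standard parts $\xi_j^*$ are distinct modulo $\mathbb Z^3$.

It follows that the mean of
$$\Big|\sum_j\sigma_je^{2\pi i\,m\cdot\xi_j^*}\Big|^2$$
over the integer covectors $m$ in any open cone equals $K$. Hence there is a bounded primitive covector $m$, in a prescribed narrow cone around $B/\varepsilon$, such that the signed measure $\sum\sigma_j\delta_{m\cdot\xi_j^*}$ on $\mathbb R/\mathbb Z$ is nonzero.

Return to the original coordinates and put $B'=(b',1)=m/m_3$. The vector $(0,0,1)$ has norm $1/\varepsilon$. So if the cone is narrow enough, $m_3$ is comparable to $1/\varepsilon$ and $b'-b\in\frac\varepsilon2\Omega_t^\circ$. At $b'$ we have
$$y(p_j-p_1)=m\cdot\xi_j/m_3+O(\varepsilon^2).$$

At $b'$, heights on the surface are defined modulo $1/m_3$. Each regular height $s$ carries finitely many leaves of $Y$, all closed on the surface. By 4.2, the sum of their rotation numbers jumps by $\sigma_j$ as $s$ crosses $h_j$. By the choice of $m$, this sum is nonzero for some $s$ at distance $\gtrsim\varepsilon$ from all the $h_j$.

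An embedded plane curve invariant under a nonzero translation has rotation number zero. So one of the leaves at height $s$ is closed in $\mathbb R^3$. Its path $\gamma$ has width $\gtrsim\varepsilon$.

This leaf crosses each gate at distinct values, which differ by multiples of $1/m_3$. So it has boundedly many $2\varepsilon$-passages. By (4), the pieces between them have spans in $\Omega_t$. ∎

**8.2. Proof of Proposition 4.4.** Write $\Omega_\gamma$ for the span of a simple closed path $\gamma$. For $A\ge1$, let $P_\gamma$ be the set of parameters within distance $A\varepsilon_t$ of $S$ at which $\gamma$ has width at least $\varepsilon_t/A$. By Lemma 8.1 there is a fixed $A$ such that, for arbitrarily large ordinary $t$,
$$\tfrac12\operatorname{area}S^*\le\sum_\gamma\operatorname{area}\big(P_\gamma+A\varepsilon_t\Omega_\gamma^\circ\big).\tag{11}$$
The sum is over simple closed paths up to translation.

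Put $P'_\gamma=P_\gamma+\frac{\varepsilon_t}{4A}\Omega_\gamma^\circ$. A symmetric convex body in the plane is covered by $CA^4$ translates of its copy scaled by $1/(4A^2)$. So each term of (11) is at most $CA^4\operatorname{area}P'_\gamma$.

By (3), $\gamma$ has positive width throughout $P'_\gamma$, so $P'_\gamma$ misses $S$. A parameter belongs to at most $2K$ of these sets, because a simple closed path of positive width is determined by the tile with its highest floor. Therefore
$$\operatorname{area}S^*\le CA^4\operatorname{area}\{b:\ 0<\operatorname{dist}(b,S)\le2A\varepsilon_t\}.$$
The right side tends to zero as $t\to\infty$, contrary to our assumption. This proves Proposition 4.4, and with it Theorems 2.3 and 2.4. ∎
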